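\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarksnumbered, plainpages]{hyperref}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\err}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{\bf Runge approximation of Hermitian-Einstein metrics by stable bundles}
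\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{\textit{2020 Mathematics Subject Classification:} 53C07; 14J60; 32E30.}

\maketitle

\begin{abstract}
We prove that on a projective manifold of any dimension $n\geq 2$, with any Gauduchon metric, every solution of the Hermitian-Einstein equation of rank $r\geq2$ near a rationally convex compact set is, after normalizing its determinant, a limit of the Hermitian-Einstein metrics of stable reflexive sheaves of rank $r$. These sheaves are vector bundles when $r\geq n$.
\end{abstract}

\section{Introduction}

Consider a complex manifold of dimension $n\geq2$ whose Hermitian form $\omega$ is Gauduchon, that is, $\partial\dbar\omega^{n-1}=0$. Write $\Lambda_\omega$ for the contraction with $\omega$, and $F_H$ for the Chern curvature of a Hermitian metric $H$ on a holomorphic vector bundle $E$. The Hermitian-Einstein equation is
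\begin{equation}\label{HE}
\sqrt{-1}\Lambda_\omega F_H=\lambda\cdot\Id_E ,
\end{equation}
with $\lambda$ a constant. The Chern connections of its solutions are the Hermitian-Yang-Mills connections.

On a compact manifold, solutions exist exactly on polystable bundles. This is the theorem of Narasimhan-Seshadri, Donaldson and Uhlenbeck-Yau (\cite{NS,Don85,UY}). It was extended to Gauduchon metrics by Buchdahl and Li-Yau (\cite{Bu,LY}, see also \cite{LT}), to Higgs bundles by Hitchin and Simpson (\cite{Hit,Sim}), and to reflexive sheaves by Bando-Siu (\cite{BS}). On non-compact manifolds, existence theorems were proved by Simpson, Ni-Ren and Mochizuki (\cite{Sim,NR,Mo}) in the K\"ahler case, and by C. Zhang, P. Zhang and X. Zhang (\cite{ZZZ}) in the Gauduchon case. The Dirichlet problem is always solvable (\cite{Don92,Z,ZZZ}). Thus the compact theory produces finite-dimensional families of solutions, described by algebraic data, while solutions on open sets depend on arbitrary functions.

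How much of the second theory is seen by the first? In real dimension four, Donaldson (\cite{Don93}) proved an analogue of Runge's theorem: local instantons are limits of global ones. His proof builds on the method of Taubes (\cite{Tau}), in which the self-dual part of the curvature is cancelled by grafting small instantons at many points. See \cite{MT} for an application and \cite{Gou} for a version for pseudo-holomorphic curves. For $n\geq3$ the instantons can no longer be placed at points. They have to follow compact subvarieties of codimension two, along which their sizes and orientations vary holomorphically, and the integrability condition $F^{0,2}=0$ is overdetermined. Gluing constructions in higher dimensions (\cite{Wal}, \cite{YL}) produce particular solutions, and we know of no earlier approximation theorem for $n\geq3$. The purpose of this paper is to prove one in all dimensions and ranks.

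From now on $X\subset\mathbb P^\nu$ is a connected projective manifold of dimension $n\geq2$, $L=\cO_X(1)$, and $\omega$ is an arbitrary Gauduchon metric on $X$. For $q=1,2$, a compact set $S\subset X$ is called \emph{$q$-rationally convex} if, for every $x\notin S$, some power of $L$ has $q$ sections which vanish at $x$ and have no common zero on $S$. For $q=1$ we say \emph{rationally convex} (compare \cite{Gue,BGS}). Examples are the Fubini-Study balls of $X$, and the sets $\{|s|\geq c\}$ with $s\in H^0(L^k)$ and $c>0$.

Given $E$ on $X$, fix a Hermitian-Einstein metric $h_0$ on the line bundle $\det E$. A metric on a sheaf with determinant $\det E$ is \emph{normalized} if it induces $h_0$. Every local solution of \eqref{HE} is conformal to a unique normalized solution. On a reflexive sheaf, a Hermitian-Einstein metric means a solution on the locally free locus which has polynomial growth along the singular set (see Section 2). On a stable sheaf there is at most one normalized such metric, and for K\"ahler $\omega$ it is the metric of Bando-Siu.

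\begin{thm}\label{thm1}
Let $E$ be a holomorphic vector bundle of rank $r\geq2$ on $X$, let $S\neq X$ be rationally convex, and let $H$ be a normalized Hermitian-Einstein metric on $E$ over a neighborhood of $S$. Then there are $\omega$-stable reflexive sheaves $\cE_j$ on $X$ of rank $r$ and determinant $\det E$, with normalized Hermitian-Einstein metrics $H_j$, and algebraic isomorphisms $\Psi_j:E\to\cE_j$ over Zariski open neighborhoods of $S$, such that
$$\Psi_j^*H_j\longrightarrow H$$
in $C^\infty$ on a fixed neighborhood of $S$. One can take
\begin{equation}\label{syz}
\cE_j=\ker\big(\sigma_j:(E\oplus\cO_X)\otimes L^{k_j}\to L^{(r+1)k_j}\big),
\end{equation}
where $\sigma_j$ is transversal to the zero section. In particular, the $\cE_j$ are vector bundles if $r\geq n$.
\end{thm}

No stability is required of $E$. For $r<n$ the sheaves are singular only along smooth subvarieties of codimension $r+1$. Some singularities should be allowed, since Hartshorne's conjecture predicts that $\mathbb P^n$ has no stable bundle of rank two for $n\geq7$.

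The first consequence is that, on the complement of a hypersurface section, the non-compact theory lies in the closure of the compact one. No condition at infinity is needed.

\begin{cor}\label{cor1}
Let $D\in|kL|$ and $r\geq2$. Every normalized Hermitian-Einstein metric on $E|_{X\setminus D}$ is a $C^\infty_{loc}$ limit of metrics $\Psi_j^*H_j$ as in Theorem \ref{thm1}.
\end{cor}

The second is that the stable sheaves on any one projective manifold already exhibit all the local behavior that the equation permits.

\begin{cor}\label{cor2}
Fix $x\in X$ and $r\geq2$. Every $SU(r)$ Hermitian-Yang-Mills connection on the Euclidean space $\mathbb C^n$ is, up to gauge, a $C^\infty_{loc}$ limit of dilations at $x$ of the Hermitian-Yang-Mills connections of stable reflexive sheaves on $X$ of rank $r$ and trivial determinant. If $r\geq n$, vector bundles suffice.
\end{cor}

Let $\Phi(K)$ be the trace-free part of $\sqrt{-1}\Lambda_\omega F_K$. As in \cite{Tau,Don93}, we extend $H$ to a global metric $K$ and remove the error $\Phi(K)$ by inserting small instantons away from $S$. We use the 't Hooft ansatz (\cite{JNR}) in its holomorphic form (\cite{AW}). It deforms $\dbar$ in the direction of a square-zero endomorphism, so that integrability holds exactly. Three further ideas make this work in higher dimensions.

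First, we measure the error in $L^1$. In this norm, singularities of codimension two cost nothing, and an upper bound on the mean curvature is as good as a two-sided bound. Second, we place $m$ instantons of size about $m^{-1/2}$ along independent random complete intersections. These may meet one another, and no separation is needed: the law of large numbers disposes of all interaction terms and leaves a source term that we can prescribe. Each round of this construction multiplies the error by at most $(1-1/r)^{1/2}$, up to an arbitrarily small loss. Third, we pass to an exact solution with the identity
\begin{equation}\label{key}
\sqrt{-1}\Lambda_\omega\partial\dbar\log\tr h=\tr\big(P\,\Phi(K)\big)+|P^{-1/2}\partial_KP|^2,\qquad P=\frac{h}{\tr h},
\end{equation}
where $h=K^{-1}H'$ and both metrics are normalized, with $H'$ Hermitian-Einstein. It is a form of the standard Bochner formula (\cite{UY,Sim}) in which only the bounded endomorphism $P$ is paired with the error. We combine it with the exhaustion by Dirichlet problems used in \cite{Sim,ZZZ}.

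Since the instantons live in codimension two, a weaker convexity is enough if one only wants to approximate the connection.

\begin{thm}\label{thm2}
Let $S\neq X$ be $2$-rationally convex, and let $E$ be a reflexive sheaf of rank $r\geq2$ on $X$ which is locally free near $S$. Let $H$ be a normalized Hermitian-Einstein metric on $E$ near $S$. Then there are $\omega$-stable reflexive sheaves $\cE_j$ of rank $r$ and determinant $\det E$, with normalized Hermitian-Einstein metrics $H_j$, and smooth bundle isomorphisms $\Psi_j:E\to\cE_j$ over a fixed neighborhood of $S$, on which
$$\Psi_j^*\dbar_{\cE_j}\to\dbar_E\quad\text{and}\quad\Psi_j^*H_j\to H\qquad\text{in }C^\infty .$$
\end{thm}

For $n=2$ every compact set is $2$-rationally convex, and this is a statement of the type proved in \cite{Don93}. For $n\geq3$ the theorem applies when $S$ is an algebraic curve, and it can fail when $S$ is an algebraic surface. It also fails if a Higgs field is added. These points are explained in Remark \ref{sharp}. The proofs give no bound on the Chern classes of $\cE_j$.

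Section 2 collects the analytic tools. Section 3 introduces the class of singular metrics that we work with and shows how to regularize them. Section 4 constructs the random complete intersections, and Section 5 uses them to decrease the error. The theorems and corollaries are proved in Section 6.

\section{Preliminary results}

Set $\Theta(K)=\sqrt{-1}\Lambda_\omega F_K$ and $\Delta=\sqrt{-1}\Lambda_\omega\partial\dbar$. Then $\Theta(e^{-w}K)=\Theta(K)+\Delta w\cdot\Id$, so $\Phi(K)$ depends only on the conformal class of $K$. For normalized $K$ we have $\Theta(K)=\Phi(K)+\lambda\cdot\Id$, where $r\lambda=\Theta(h_0)$.

We compute at a point in holomorphic coordinates with $\omega=\sqrt{-1}\sum dz_j\wedge d\bar z_j$ there. Then $\Delta=\sum\partial_j\partial_{\bar j}$, and the forms $dz_j,d\bar z_j$ have norm one. Endomorphisms carry the Hilbert-Schmidt norm. For a bundle-valued $(0,1)$-form $\alpha$ we put $\dv\alpha=\sqrt{-1}\Lambda_\omega\partial_K\alpha=\sum\nabla_j\alpha_j$.

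Integrals are taken against $\omega^n/n!$, and the Gauduchon condition says that $\int_X\Delta w=0$ for smooth $w$. The degree of a sheaf is the integral of $\Theta$ for a smooth metric on its determinant. Elliptic theory for the adjoint of $\Delta$ gives, by duality,
\begin{equation}\label{L1}
\|w-\bar w\|_{L^1}\leq C\|\Delta w\|_{L^1},
\end{equation}
where $\bar w$ is the average of $w$.

The bundle $L$ carries the Fubini-Study metric. For $y\in X$, let $\ell_y\in H^0(L)$ be the inner product with a unit vector lying over $y$, chosen measurably in $y$. Thus $|\ell_y|\leq1$, with equality only at $y$.

If $\cF'$ is a holomorphic subbundle of $(\cF,K)$ with orthogonal projection $\pi$, then
\begin{equation}\label{sub}
\Theta(K|_{\cF'})\leq\pi\Theta(K)\pi,\qquad \tr\Theta(K|_{\cF'})=\tr(\pi\Theta(K))-|\dbar\pi|^2 .
\end{equation}
Applied to the diagonal of $\cF\oplus\cF$, this gives
\begin{equation}\label{sum}
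\langle\Theta(K_1+K_2)v,v\rangle_{K_1+K_2}\leq\langle\Theta(K_1)v,v\rangle_{K_1}+\langle\Theta(K_2)v,v\rangle_{K_2}.
\end{equation}

To prove \eqref{key}, start from $F_{H'}=F_K+\dbar(h^{-1}\partial_Kh)$, which gives
$$\Delta\tr h=\tr(h\Phi(K))+|h^{-1/2}\partial_Kh|^2 .$$
Substitute $\partial_Kh=\tr h\,(\partial_KP+P\,\partial\log\tr h)$. Since $\tr P=1$ and $\tr\partial_KP=0$, the last term equals $\tr h\,(|P^{-1/2}\partial_KP|^2+|\partial\log\tr h|^2)$, and \eqref{key} follows.

We use the following known results.

\begin{prop}\label{known}
\begin{enumerate}
\item {\rm(\cite{LY,LT})} A stable vector bundle on a compact Gauduchon manifold has a Hermitian-Einstein metric.
\item {\rm(\cite{Don92,Z}, \cite[Theorem 5.1]{ZZZ})} On a compact connected Gauduchon manifold with non-empty smooth boundary, \eqref{HE} has a unique solution, smooth up to the boundary, with any given smooth boundary values.
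\item {\rm(\cite[Proposition 3.5 and Section 5]{ZZZ})} Solutions of \eqref{HE} which are uniformly equivalent to a background metric satisfy interior estimates of all orders. The constants depend only on the equivalence constant and on $C^\infty$ bounds for $\omega$, the holomorphic structure and the background metric.
\end{enumerate}
\end{prop}

\begin{lem}\label{convex}
Let $q\in\{1,2\}$.
\begin{enumerate}
\item For $a_1,\dots,a_q\in H^0(L^k)$, the set $\{\max_i|a_i|\geq1\}$ is $q$-rationally convex.
\item If $S$ is $q$-rationally convex, so is $S\cup\{x_1\}$ for every $x_1\in X$. Every neighborhood of $S$ contains a $q$-rationally convex compact set with $S$ in its interior.
\end{enumerate}
\end{lem}

\begin{proof}
If $\max_i|a_i(x)|<1$, subtract from each $a_i$ the multiple of $\ell_x^k$ which agrees with it at $x$. The new sections vanish at $x$ and have no common zero on the set in (1).

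For the first claim in (2), perturb one of the sections associated with $x\notin S\cup\{x_1\}$ by a small section which vanishes at $x$ but not at $x_1$. For the second, cover the complement of an open neighborhood of $S$ by finitely many sets $\{\max_i|a_i|<1\}$ with $\max_i|a_i|>2$ on $S$. The intersection of their complements is $q$-rationally convex by (1).
\end{proof}

\begin{lem}\label{germ}
Choose coordinates centered at $x\in X$ in which $\omega$ is standard at $x$. Let $\omega_t$ be $t^{-2}$ times the pull-back of $\omega$ by $z\mapsto tz$, so that $\omega_0$ is Euclidean.
\begin{enumerate}
\item On the trivial bundle over a closed ball in $\mathbb C^n$, every solution of $\Phi=0$, $\det=1$ for $\omega_0$ is a smooth limit, as $t\to0$, of solutions for $\omega_t$.
\item For $r\geq2$ there is a solution of $\Phi=0$ for $\omega$ on the trivial rank $r$ bundle near $x$, such that no non-zero trace-free endomorphism is parallel on a ball around $x$.
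\end{enumerate}
\end{lem}

\begin{proof}
At a Euclidean solution, the linearized equation is a multiple of $\nabla^*\nabla$ on trace-free Hermitian endomorphisms. It is invertible with Dirichlet conditions. By the implicit function theorem, the solution can be continued smoothly in $t$ and in the boundary values. This proves (1).

For (2), take trace-free Hermitian matrices $A_1,A_2$ such that only scalars commute with both. The matrix function
$$A(z)=A_1(|z_1|^2-|z_2|^2)+A_2(z_1\bar z_2+z_2\bar z_1)$$
is harmonic. Let $H_{t,s}$ be the solution for $\omega_t$ on the unit ball with boundary values $e^{sA}$. Then $H_{t,0}=\Id$ and $\partial_sH_{0,s}|_{s=0}=A$. So the curvature at the origin is $-s(\partial\dbar A+o(1))$ as $(t,s)\to0$. For small non-zero $t$ and $s$, only scalars commute with its components. A parallel endomorphism commutes with the curvature, and (2) follows by scaling back.
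\end{proof}

We call an algebraic subset $T\subset X$ \emph{thin} if it has codimension at least two. Let $\tau$ be a regularized distance from $T$. It is smooth off $T$, comparable to the distance from $T$, and satisfies $|\nabla^k\tau|\leq C_k\tau^{1-k}$. (Put $\tau=1$ if $T=\emptyset$.) We have $\mathrm{Vol}\{\tau<\eps\}=O(\eps^4)$, hence $\tau^{-2}\in L^1$. We fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$.

Let $\cF$ be a reflexive sheaf which is locally free off $T$. An \emph{embedding off $T$} is a morphism $\iota:\cF\to B$ to a vector bundle which is injective on the fibers over $X\setminus T$. One exists for $T=\Sing\cF$: dualize a surjection from a vector bundle onto $\cF^*$. A metric $\iota^*K_B$, with $K_B$ smooth on $B$, is called \emph{induced}. By \eqref{sub}, it satisfies $\Theta(\iota^*K_B)\leq C\cdot\Id$, with $C$ depending only on $K_B$.

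A $C^2$ metric on $\cF|_{X\setminus T}$ is \emph{moderate} if, for all $k$, every global section of $\cF\otimes L^k$ or $\cF^*\otimes L^k$ has norm $O(\tau^{-M})$ for some $M$. This is the growth condition meant in the introduction. By \L ojasiewicz's inequality for the minors of $\iota$, induced metrics are moderate. The same inequality, applied to the matrix which pairs generating sections of $\cF\otimes L^k$ and $\cF^*\otimes L^k$, shows that any two moderate metrics satisfy $K_1\leq C\tau^{-M}K_2$. So a metric is moderate if and only if it is comparable, up to powers of $\tau$, to an induced one. In particular, moderateness passes to determinants and to normalizations. It also passes to saturated subsheaves, after $T$ is enlarged.

\begin{lem}\label{remov}
\begin{enumerate}
\item Let $w\in C^2(X\setminus T)$ satisfy $|w|\leq C(1+|\log\tau|)$. If $\Delta w$ is bounded on one side by an integrable function, then $\Delta w\in L^1$ and $\int_X\Delta w=0$.
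\item If $K$ is moderate and $\tr\Theta(K)$ is bounded above by an integrable function, then $\tr\Theta(K)\in L^1$ and $\int_X\tr\Theta(K)=\deg\cF$.
\item Let $K_j$ and $K$ be moderate metrics on sheaves of the same rank and degree. Suppose that $\Theta(K_j)\leq w_0\cdot\Id$ with $0\leq w_0\in L^1$, and that the eigenvalues of $\Theta(K_j)$ converge almost everywhere to those of $\Theta(K)$. Then $|\Phi(K_j)|\to|\Phi(K)|$ in $L^1$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Delta^*1=0$, we have
$$\int_X\chi(\tau/\eps)\Delta w=\int_Xw\,\Delta^*\chi(\tau/\eps)=O(\eps^2|\log\eps|).$$
Fatou's lemma and dominated convergence give (1). For (2), apply (1) to the logarithm of the quotient of $\det K$ by a smooth metric on $\det\cF$.

In (3), the non-negative functions $rw_0-\tr\Theta(K_j)$ converge almost everywhere. By (2), they and their limit have the same integral, so they converge in $L^1$. They dominate $|w_0\Id-\Theta(K_j)|$, and hence $|\Phi(K_j)|$.
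\end{proof}

In the same way, the metrics of Bando-Siu are covered by our definition: by \cite[Theorem 2]{BS}, local sections of the sheaf and of its dual have bounded norm, so these metrics are moderate. Suppose that $H_1,H_2$ are normalized moderate Hermitian-Einstein metrics on a stable sheaf. Then \eqref{key} and Lemma \ref{remov}(1) show that $P$ is parallel. So $P$ is holomorphic, hence scalar, and $H_1=H_2$. This is the uniqueness stated in the introduction.

\section{Models and their regularization}

In Sections 3--5 we fix $q\in\{1,2\}$, a $q$-rationally convex set $S$, and a reflexive sheaf $E$ of rank $r\geq2$.

\begin{defn}
A \emph{model} is a triple $(\cF,T,K)$ with the following properties.
\begin{enumerate}
\item $\cF$ is a reflexive sheaf of rank $r$, with a given isomorphism $\det\cF\cong\det E$.
\item $T$ is a thin set which contains $\Sing\cF$ and is disjoint from $S$.
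\item $K$ is a normalized moderate $C^2$ metric on $\cF|_{X\setminus T}$ which is smooth near $S$, and $\Phi(K)\in L^1$.
\end{enumerate}
Its \emph{error} is $\err(K)=\int_{X\setminus S}|\Phi(K)|$. The model is \emph{regular} if $K$ is conformal to a metric induced by an embedding off $T$.
\end{defn}

For an induced metric the condition $\Phi\in L^1$ is automatic, by the upper bound on $\Theta$ and Lemma \ref{remov}(2).

We say that models $(\cF_j,T_j,K_j)$ \emph{converge on $S$} to $(\cF,T,K)$ if there are smooth isomorphisms $\Psi_j:\cF\to\cF_j$ near $S$ such that $\Psi_j^*\dbar_{\cF_j}\to\dbar_\cF$ and $\Psi_j^*K_j\to K$, uniformly on $S$ with all derivatives. If $q=1$, we also require that $\Psi_j$ be an algebraic isomorphism over the complement of a divisor in some $|kL|$ which is disjoint from $S$. By the diagonal argument, a limit of limits is again a limit.

\begin{prop}\label{reg}
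Let $(\cF,T,K)$ be a model, and let $\iota:\cF\to B$ be an embedding off a thin set $T'\supset\Sing\cF$ disjoint from $S$. Then there are regular models $(\cF,T',K_j)$, defined by $\iota$, which converge on $S$ to $(\cF,T,K)$ and satisfy $\err(K_j)\to\err(K)$.
\end{prop}

\begin{proof}
Let $\tau$ refer to $T\cup T'$, and let $K_0=\iota^*K_B$ be induced. Choose $M$ with $K\leq C\tau^{-M}K_0$, and set
$$K_\eps=\chi_\eps^2K+\eps\,\tau^{-M-3}K_0,\qquad\chi_\eps=\chi(\tau/\eps).$$
This metric is moderate and is conformal to $K_0$ near $T\cup T'$. It converges to $K$ locally in $C^2$ off $T\cup T'$, and smoothly near $S$.

The second summand has $\Theta\leq C\tau^{-2}\Id$. The first has $\Theta=\Theta(K)-\Delta\log\chi_\eps^2\cdot\Id$ where $\chi_\eps>0$. The function $\chi_\eps^2|\Delta\log\chi_\eps^2|$ is at most $C\eps^{-2}$ and is supported in $\{\tau\leq\eps\}$. On this set $K\leq C\eps^2K_\eps$. So \eqref{sum} gives
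$$\Theta(K_\eps)\leq\big(|\Theta(K)|+C\tau^{-2}\big)\Id$$
with $C$ independent of $\eps$. By Lemma \ref{remov}(3), $\err(K_\eps)\to\err(K)$.

Now multiply $K_\eps$ by a positive smooth function so that it equals $K_0$ near $T\cup T'$. Approximate the result in $C^2$ by a smooth metric, without changing it near $S\cup T\cup T'$. Extend this metric to $B$ by using $K_B$ on the $K_B$-orthogonal complement of $\cF$. The extension equals $K_B$ near $T\cup T'$, so it is smooth on $X$. Normalizing the induced metrics gives the $K_j$.
\end{proof}

The next proposition removes the singularities when $r\geq n$. The use of generic sections goes back to Kleiman (\cite{Kl}).

\begin{prop}\label{deform}
Let $q=1$ and let $E$ be locally free. Let $(\cF,T,K)$ be a model such that $\cF\cong E$ off a divisor in some $|k_0L|$ disjoint from $S$. Then there are regular models $(\cF_j,\Sing\cF_j,K_j)$, with $\cF_j$ of the form \eqref{syz}, which converge on $S$ to $(\cF,T,K)$ and satisfy $\err(K_j)\to\err(K)$.
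\end{prop}

\begin{proof}
Clearing denominators gives, for arbitrarily large $k$, a morphism $\cF\to E\otimes L^k$ which is an isomorphism over $S$. Put $B=(E\oplus\cO_X)\otimes L^k$ and $A=\det B\otimes(\det\cF)^{-1}\cong L^{(r+1)k}$. Take $k$ so large that $\cF^*\otimes B$ and $B^*\otimes A=(E^*\oplus\cO_X)\otimes L^{rk}$ are globally generated.

A generic small perturbation $\iota:\cF\to B$ of our morphism drops rank only in codimension two. So it is an embedding off a thin set $T'$ disjoint from $S$, and its first component is still an isomorphism over $S$. The maximal minors of $\iota$ define $\sigma:B\to A$, and $0\to\cF\to B\to A\to0$ is exact off $T'$. By Proposition \ref{reg} we may assume that $K$ is conformal to $\iota^*K_B$.

By Bertini's theorem there are transversal sections $\sigma_j\to\sigma$ of $B^*\otimes A$. The sheaf $\cF_j=\ker\sigma_j$ is reflexive with determinant $\det B\otimes A^{-1}\cong\det E$. By the Koszul resolution, its singular set is the zero set of $\sigma_j$, which is smooth of codimension $r+1$ or empty. Let $K_j$ be the normalization of $K_B|_{\cF_j}$. Lemma \ref{remov}(3), applied to the induced metrics, gives $\err(K_j)\to\err(K)$.

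Finally, the component of $\sigma$ on the summand $L^k$ is a section of $L^{rk}$ with no zero on $S$. The same holds for $\sigma_j$ when $j$ is large. Off the zeros of these two sections, both $\cF$ and $\cF_j$ project isomorphically onto $E\otimes L^k$. The resulting isomorphisms $\Psi_j$ give the convergence on $S$.
\end{proof}

\section{Random complete intersections}

Let $f=(f_1,f_2)^{t}\in H^0(L^k)^2$ be transversal to the zero section. Write $Z_f=\{f=0\}$, and let $d$ be the distance from $Z_f$. The $2\times2$ matrix $Q=\nabla f(\nabla f)^*+|f|^2\Id$ is positive definite on $X$, and $\det Q=|\nabla f_1\wedge\nabla f_2|^2$ on $Z_f$. On $X\setminus Z_f$ define
$$U_f=\frac{(\det Q)^{-1/2}}{f^*Q^{-1}f},\qquad(\theta_1,\theta_2)=\frac{f^*Q^{-1}}{f^*Q^{-1}f},\qquad\eta_f=\theta_1\dbar\theta_2-\theta_2\dbar\theta_1 .$$
Thus $\eta_f$ is a $(0,1)$-form of Bochner-Martinelli type with values in $L^{-2k}$. Put $v_{f,1}=\theta_2/f_1$ and $v_{f,2}=-\theta_1/f_2$. From $\theta_1f_1+\theta_2f_2=1$ we obtain
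\begin{equation}\label{cocycle}
\eta_f=\dbar v_{f,i}\ \text{ on }\{f_i\neq0\},\qquad v_{f,1}-v_{f,2}=\frac1{f_1f_2}.
\end{equation}
Let $\delta_0(f)$ denote the pull-back by $f$, in a unitary frame, of the Dirac mass on $\mathbb C^2$.

\begin{lem}\label{local}
Uniformly for $f$ in a compact set of transversal pairs, $U_f$ is comparable to $d^{-2}$ and to $|f|^{-2}$, and
\begin{gather}
|\partial U_f|+|\eta_f|+|\Delta U_f|+|\dv\eta_f|\leq Cd^{-3},\label{loc1}\\
\big||\eta_f|^2-|\partial U_f|^2\big|+|\Lambda_\omega(\partial U_f\wedge\eta_f)|\leq Cd^{-5}\label{loc2}
\end{gather}
on $X\setminus Z_f$. The distributional Laplacian of $U_f$ on $X$ is
\begin{equation}\label{loc3}
\Delta U_f-\pi^2|\nabla f_1\wedge\nabla f_2|\,\delta_0(f),
\end{equation}
where $\Delta U_f\in L^1$ is the pointwise Laplacian.
\end{lem}

\begin{proof}
We only need to consider $x$ near $Z_f$. Let $x_0\in Z_f$ be a nearest point, and take a holomorphic frame of $L^k$ of norm one at $x_0$. Put $A=Q(x_0)^{-1/2}$ and $w=Af$. Then $w=(w_1,w_2)$ is part of a system of coordinates $z$ centered at $x_0$ in which $\omega$ is standard at $x_0$. At $x$, both $|z|$ and $|w|$ are comparable to $d$.

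Replace $Q$ and the norm of the frame by their values at $x_0$. Then $U_f$ and $\eta_f$ become
$$U^0=\frac{\det A}{|w|^2},\qquad\eta^0=\det A\;\frac{\bar w_1d\bar w_2-\bar w_2d\bar w_1}{|w|^4}.$$
The coefficients have been changed by smooth functions which are $O(|z|)$. By homogeneity in $w$, the $j$-th derivatives of $U_f-U^0$ at $x$ are $O(d^{-1-j})$, and those of $\eta_f-\eta^0$ are $O(d^{-2-j})$. For the Euclidean metric, direct calculation gives
$$\Delta U^0=0,\qquad\dv\eta^0=0,\qquad|\eta^0|=|\partial U^0|,\qquad\Lambda(\partial U^0\wedge\eta^0)=0 .$$
At $x$, the form $\omega$ differs from the Euclidean one by $O(d)$. This proves \eqref{loc1} and \eqref{loc2}.

For \eqref{loc3}, apply Green's formula outside a tube of radius $\eps$ around $Z_f$. Its boundary has area $O(\eps^3)$, so only the flux of $U^0$ survives as $\eps\to0$. Now use $\Delta|w|^{-2}=-\pi^2\delta_0(w)$ and $\delta_0(w)=(\det A)^{-2}\delta_0(f)$.
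\end{proof}

We next show that the singular term in \eqref{loc3}, weighted by a holomorphic section, can be given any average that we like outside $S$. The proof uses Gaussian sections, as in \cite{SZ}, with a mean that pushes the zeros away from $S$. Call $f$ \emph{admissible} if it is transversal and $Z_f\cap S=\emptyset$, and if moreover $f_1$ has no zero on $S$ in the case $q=1$.

\begin{prop}\label{source}
Let $b\in\mathbb Z$, $\eps>0$ and $0\leq p_0\in C_c(X\setminus S)$. There is a random pair $(f,\rho)$ whose law is a finite convex combination of product measures on spaces $H^0(L^k)^2\times H^0(L^{2k-2b})$, with the following properties.
\begin{enumerate}
\item In each product, $f$ has a smooth density with compact support in the set of admissible pairs, and $\rho$ ranges over a compact set of squares of sections.
\item The function
$$\cD(x)=\pi^2\,\EE\big[\,|\rho(x)|\,|\nabla f_1\wedge\nabla f_2|(x)\,\delta_0(f(x))\big]$$
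satisfies $\|\cD-p_0\|_{L^1}<\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
We may use a finite measure in place of a probability measure, since dividing it by its mass and multiplying $\rho$ by the same number does not change $\cD$. Then $\cD$ is additive in the measure. By a partition of unity, we may assume that $p_0$ is supported in
$$V=\{|a_1|<\tfrac12,\ |a_2|<\tfrac12\},$$
where $a_1,a_2\in H^0(L^{k_0})$ satisfy $\max_i|a_i|>2$ on $S$, and $a_2=0$ if $q=1$.

Let $k=k_0l$ with $l$ large. Let $g_1,g_2$ be independent standard Gaussian polynomials of degree $k$ on $\mathbb C^{\nu+1}$, for the unitarily invariant norm in which $z_0^k$ has length one. Put $f_i=a_i^l+g_i|_X$. For large $k$, this is a non-degenerate Gaussian on $H^0(L^k)^2$. Expanding at $[1:0:\cdots:0]$ and using unitary invariance, we see the following at each $x\in X$. We have $|g(x)|\leq\|g\|$, and $g_i(x)$ is a standard complex Gaussian. The derivative $\nabla g_i(x)$ is independent of $g_i(x)$ and equals $\sqrt k\,\zeta_i$, where $\zeta_i$ is a non-degenerate Gaussian covector whose law does not depend on $k$. Hence
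\begin{align*}
D_k&:=\pi^2\,\EE\big[|\nabla f_1\wedge\nabla f_2|\,\delta_0(f)\big]\\
&=e^{-|a_1^l|^2-|a_2^l|^2}\,\EE\big|(\nabla a_1^l+\sqrt k\,\zeta_1)\wedge(\nabla a_2^l+\sqrt k\,\zeta_2)\big| .
\end{align*}
Since $|\nabla a_i^l|\leq Cl(1+|a_i^l|)$, we have $D_k\leq Ck^2$ on $X$. On $V$, the functions $D_k/k$ converge uniformly to $D_\infty=\EE|\zeta_1\wedge\zeta_2|$, which is continuous and positive.

Restrict the measure to the open set $\mathcal G=\{\sup_X|g|<2^l\}$, and call the resulting function $D_k'$. Every transversal $f\in\mathcal G$ is admissible. For $x\in V$, the conditional expectation of $\|g\|^2$ given $f(x)=0$ is $O(k^\nu)$. By the inequalities of Chebyshev and Cauchy-Schwarz,
$$0\leq D_k-D_k'\leq Ck^{1+\nu/2}\,2^{-l}\quad\text{on }V .$$
So $D_k'/k\to D_\infty$ uniformly on $V$, and $D_k'\leq Ck^2$ on $X$.

By Laplace's method there is a positive continuous function $c$ on $X$ such that
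$$k^n\int_X|\ell_y(x)|^{2k-2b}\varphi(y)\,\frac{\omega^n(y)}{n!}\longrightarrow c(x)\varphi(x)$$
uniformly, for every continuous $\varphi$. Take $\rho=\ell_y^{2k-2b}$, where $y$ is distributed with density $k^{n-1}p_0/(cD_\infty)$, and let $R_k(x)$ be the integral of $|\rho(x)|$. Then $kR_k\to p_0/D_\infty$ uniformly, and $R_k$ is exponentially small in $k$ outside $V$. Therefore $R_kD_k'\to p_0$ uniformly on $X$.

Fix a large $k$. For each $x$, almost every $f$ with $f(x)=0$ is transversal, by Bertini's theorem. Multiply the Gaussian density by smooth compactly supported functions which increase to the characteristic function of the transversal part of $\mathcal G$. The corresponding functions $\cD$ increase to $R_kD_k'$, and so converge to it in $L^1$.
\end{proof}

\section{Decreasing the mean curvature}

We begin with the curvature of the ansatz. Let $(\cF,K)$ be a Hermitian holomorphic bundle over an open set. Let $N$ be a holomorphic section of $\mathrm{End}\,\cF\otimes L^{2b}$ which has rank one at each point and satisfies $N^2=0$. Let $\Pi_1,\Pi_2,\Pi_3$ be the orthogonal projections onto $\mathrm{im}\,N$, $\ker N\ominus\mathrm{im}\,N$ and $(\ker N)^\perp$. Put
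$$\xi=\Pi_1-\Pi_3=\frac{[N,N^*]}{|N|^2},\qquad\beta=1+\sum_i\big(|\nabla\Pi_i|^2+|\nabla^2\Pi_i|\big).$$
Let $\eta$ be a $\dbar$-closed $(0,1)$-form with values in $L^{-2b}$, and let $\phi\geq\frac12$ be a function. Set
\begin{equation}\label{ansatz}
\gamma=\eta N,\qquad\dbar'=\dbar+\gamma,\qquad K'=K(\phi^{-\xi}\,\cdot\,,\cdot\,).
\end{equation}
The operator $\dbar'$ is integrable, because $\dbar\gamma=0$ and $\gamma\wedge\gamma=0$. The holomorphic structure and the metric on the determinant are unchanged. For a $(1,0)$-form $\zeta$ define the real quadratic expression
$$\cQ(\zeta,\gamma)=(|\gamma|^2-|\zeta|^2)\,\xi-2\sum_j\big(\zeta_j\gamma_j+\bar\zeta_j\gamma_j^*\big).$$

\begin{lem}\label{curv}
The Chern connection of $(\dbar',K')$ satisfies
$$\phi^{-\xi/2}\,\Phi(K')\,\phi^{\xi/2}=\Phi(K)+\frac{\Delta\phi\cdot\xi+\dv\gamma+(\dv\gamma)^*}{\phi}+\frac{\cQ(\partial\phi,\gamma)}{\phi^2}+R,$$
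where $|R|\leq C\beta\,(|\phi-1|+|\partial\phi|+|\gamma|)$ and $C$ depends only on $n$ and $r$.
\end{lem}

\begin{proof}
The map $\phi^{-\xi/2}$ is an isometry from $K'$ to $K$. It carries $\dbar'$ to $\dbar+\alpha$ for some $(0,1)$-form $\alpha$. The operator $\dbar$ is upper triangular with respect to the $\Pi_i$. Calling its off-diagonal entries $c_{12},c_{23},c_{13}$, we find
\begin{gather*}
\alpha=\tfrac12\dbar\log\phi\cdot\xi+\phi^{-1}\gamma+\alpha_0,\\
\alpha_0=(\phi^{-1/2}-1)(c_{12}+c_{23})+(\phi^{-1}-1)c_{13}.
\end{gather*}
The Chern connection changes by $\alpha-\alpha^*$. So $\Theta$ changes by
$$\dv\alpha+(\dv\alpha)^*+\sum_j[\alpha_j,\alpha_j^*],$$
which is trace-free. Since $\phi\geq\frac12$, we have
$$|\alpha_0|\leq C\beta^{1/2}\min(1,|\phi-1|),\qquad|\dv\alpha_0|\leq C\beta(|\phi-1|+|\partial\phi|).$$
Hence every term which contains $\alpha_0$ or $\nabla\xi$ may be put into $R$.

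Write $\phi_j=\partial_j\phi$. What remains of $\dv\alpha$ is
$$\tfrac12\Delta\log\phi\cdot\xi+\phi^{-1}\dv\gamma-\phi^{-2}\sum_j\phi_j\gamma_j .$$
Using $[\xi,\gamma_j]=2\gamma_j$ and $[\gamma_j,\gamma_j^*]=|\gamma_j|^2\xi$, what remains of the commutators is
$$\phi^{-2}\Big(|\gamma|^2\xi-\sum_j(\phi_j\gamma_j+\bar\phi_j\gamma_j^*)\Big).$$
The formula now follows from $\Delta\log\phi=\phi^{-1}\Delta\phi-\phi^{-2}|\partial\phi|^2$.
\end{proof}

The following proposition is the main step. It says that any non-negative multiple of $\xi$ can be added to the error outside $S$.

\begin{prop}\label{step}
Let $(\cF,T,K)$ be a regular model. Let $N_0\in H^0(\mathcal{E}nd\,\cF\otimes L^{k})$ have generic rank one and square zero, and put $\xi=[N_0,N_0^*]/|N_0|^2$. Let $\eps>0$, and let $p\in L^1(X)$ be non-negative and zero on $S$. Then there are models $(\cF_m,T_m,K_m)$ which converge on $S$ to $(\cF,T,K)$ and satisfy
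$$\limsup_{m\to\infty}\err(K_m)\leq\int_{X\setminus S}|\Phi(K)+p\,\xi|+\eps .$$
\end{prop}

\begin{proof}
$\bullet$ \emph{Step 1. We damp $N_0$ near its bad set.} Multiplying $N_0$ by a section of $L$ if necessary, we assume that $k$ is even. Choose a non-zero section $s_0$ of a power of $L$ whose zero set $Y$ contains $T$ and the zeros of $N_0$. The norm and connection on $\mathrm{End}\,\cF$ depend only on the conformal class of $K$. So we may compute them by viewing $\cF|_{X\setminus Y}$ as a subbundle of a smooth Hermitian bundle $B$ on $X$.

The orthogonal projections of $B$ onto $\cF$, $\ker N_0$ and $\mathrm{im}\,N_0$ are smooth homogeneous functions of holomorphic Pl\"ucker vectors, and these vectors vanish only within $Y$. By \L ojasiewicz's inequality, the quantities $\Pi_i$, $N_0$, $|N_0|^{\pm1}$ and their derivatives of order at most three are $O(|s_0|^{-M})$ for some $M$. Put $N=s_0^{2l}N_0$ with $l$ large, and let $2b$ be its degree. Then $\xi$ is unchanged. The function $|N|$ extends by zero to a $C^2$ function on $X$, each $|N|\Pi_i$ extends by zero to a $C^2$ section on $X\setminus T$, and
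\begin{equation}\label{damp}
|\nabla N|+\beta\big(|N|+\big|\partial|N|\big|\big)\leq C\quad\text{on }X\setminus Y .
\end{equation}

Approximate $p$ in $L^1$ by $|N|p_0$ with $0\leq p_0\in C_c(X\setminus(S\cup Y))$. Proposition \ref{source} then gives a random pair $(f,\rho)$ such that $p_1=|N|\cD$ satisfies $\|p_1-p\|_{L^1}<\eps/2$.

\smallskip
$\bullet$ \emph{Step 2. One random instanton.} Replace $\rho$ by $\pm\rho$ with an independent fair sign. For a small constant $t>0$ put
$$\kappa=|\rho||N|,\qquad G=\kappa\,\big(1-\chi(|f|/t)\big)\,U_f,\qquad\Gamma=\rho\,\eta_fN,\qquad\bar G=\EE\,G .$$
The law of $f(x)$ in $\mathbb C^2$ has a density which is bounded uniformly in $x$. It follows that
\begin{equation}\label{moment}
\EE\,d(x)^{-3}\leq C\quad\text{for all }x\in X,
\end{equation}
and that $\bar G\leq Ct^2$. We fix $t$ so small that $\bar G\leq\frac12$ and that $G$ vanishes on a fixed neighborhood of $S$. From now on, constants may depend on all the data chosen so far, but not on $x$ or on the integer $m$ below.

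The function $\bar G$ is $|N|$ times a smooth function. Indeed, $|\rho|$ is smooth because $\rho$ is a square. Locally in $x$, use $w=f(x)$ as two of the linear coordinates on the space of pairs. In these coordinates all $x$-derivatives of the integrand are $O(|w|^{-2})$, which is integrable on $\mathbb C^2$.

The functions $\kappa\geq0$ are uniformly bounded in $C^2(X)$, so $|\partial\kappa|^2\leq C\kappa$. By \eqref{loc1} and \eqref{damp}, on $X\setminus(Y\cup Z_f)$ we have
\begin{equation}\label{lin}
\beta\,(G+|\partial G|+|\Gamma|)+|\Delta G|+|\dv\Gamma|\leq Cd^{-3}.
\end{equation}
Where $|f|<t/2$, \eqref{loc1} and \eqref{loc2} give
$$|\cQ(\partial G,\Gamma)|\leq C\big(\kappa^2d^{-5}+\kappa|\partial\kappa|d^{-5}+|\partial\kappa|^2d^{-4}\big)\leq C\kappa d^{-5}\leq CGd^{-3}.$$
Elsewhere $d$ is bounded below. Since $\partial\bar G$ is bounded, the variable $W=(\partial G-\partial\bar G,\Gamma)$ therefore satisfies
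\begin{equation}\label{quad}
|\cQ(W)|\leq C(1+G)d^{-3}.
\end{equation}
Pair with test functions and use Fubini's theorem and \eqref{loc3}. We find that, for almost every $x$,
\begin{equation}\label{means}
\EE\,W=0,\qquad\EE\dv\Gamma=0,\qquad\EE\,\Delta G-\Delta\bar G=p_1 .
\end{equation}
In particular $p_1$ is bounded.

\smallskip
$\bullet$ \emph{Step 3. The law of large numbers.} Take independent copies $(f_a,\rho_a)$, $1\leq a\leq m$. Define $(\dbar',K')$ by \eqref{ansatz}, with
$$\phi=1+\frac1m\sum_a(G_a-\bar G),\qquad\gamma=\frac1m\sum_a\Gamma_a .$$
For each $a$ we have
\begin{equation}\label{lower}
\phi\geq\tfrac12+G_a/m .
\end{equation}
We claim that
\begin{equation}\label{LLN}
\EE\int_X\big|\phi^{-\xi/2}\Phi(K')\phi^{\xi/2}-\Phi(K)-p_1\xi\big|\longrightarrow0\quad\text{as }m\to\infty .
\end{equation}
By dominated convergence, it is enough to fix $x\notin Y$ satisfying \eqref{means}, and to show that the expectation of the integrand at $x$ is at most $C$ and tends to zero. We go through the terms in Lemma \ref{curv}.

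Each of $\beta(\phi-1)$, $\beta\,\partial\phi$, $\beta\gamma$, $\dv\gamma$ and $\Delta\phi-p_1$ is an average of $m$ independent identically distributed variables of mean zero. Their first absolute moments are at most $C$, by \eqref{damp}, \eqref{moment} and \eqref{lin}. So these averages tend to zero in mean. As $\phi^{-1}\leq2$, this deals with $R$, with the terms in $\dv\gamma$, and with
$$\phi^{-1}\Delta\phi-p_1=\phi^{-1}\big(\Delta\phi-p_1-(\phi-1)p_1\big).$$

Let $\mathcal B$ be the symmetric bilinear form of $\cQ$. The remaining term is
$$\frac{\cQ(\partial\phi,\gamma)}{\phi^2}=\frac1{m^2\phi^2}\sum_a\cQ(W_a)+\frac1{m^2\phi^2}\sum_{a\neq a'}\mathcal B(W_a,W_{a'}).$$
By \eqref{quad} and \eqref{lower}, the first sum has expected norm at most
$$C\,\EE\Big[d^{-3}\min\Big(1,\frac{1+G}m\Big)\Big].$$
This is at most $C$ and tends to zero, by \eqref{moment}.

The second sum has expected norm at most $C(\EE|W|)^2\leq C$, by independence. It tends to zero by the usual truncation argument for $U$-statistics. Namely, given $\delta>0$, write $W=W'+W''$ with both parts of mean zero, $W'$ bounded and $\EE|W''|<\delta$. Then $m^{-2}\sum_{a\neq a'}\mathcal B(W_a',W_{a'}')$ has second moment $O(m^{-2})$, and the other terms have expected norm at most $C\delta$. This proves \eqref{LLN}.

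On a fixed neighborhood of $S$ we have $\phi=1$. There the $\Gamma_a$ have mean zero and are uniformly bounded with all derivatives. So $\gamma\to0$ in mean in every Sobolev norm on that neighborhood. If $q=1$, the same holds for $m^{-1}\sum_a\rho_av_{f_a,1}$. By Markov's inequality and a diagonal argument, we can choose one outcome for each large $m$ so that the integral in \eqref{LLN} and all these norms tend to zero.

\smallskip
$\bullet$ \emph{Step 4. The outcome is a model.} The set $T_m=T\cup\bigcup_aZ_{f_a}$ is thin and disjoint from $S$, and $\dbar'$ is a holomorphic structure over $X\setminus T_m$. For $I=(i_a)\in\{1,2\}^m$, let $X_I\subset X\setminus T$ be the set where no $(f_a)_{i_a}$ vanishes, and put $v_I=m^{-1}\sum_a\rho_av_{f_a,i_a}$. By \eqref{cocycle} and $N^2=0$, the map
$$\Id-v_IN:(\cF,\dbar)\to(\cF,\dbar')$$
is a holomorphic isomorphism over $X_I$. The transition maps $\Id+(v_I-v_{I'})N$ are algebraic and unipotent. So $(\cF,\dbar')$ is an algebraic vector bundle on $X\setminus T_m$. Its direct image $\cF_m$ on $X$ is a reflexive sheaf with determinant $\det\cF$.

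Write $\phi=1+\psi|N|$, where $\psi$ is smooth off $\bigcup_aZ_{f_a}$. Then
$$\phi^{-\xi}=\Id-\phi^{-1}\psi|N|\Pi_1+\psi|N|\Pi_3 .$$
By Step 1, $K_m=K'$ is of class $C^2$ on $X\setminus T_m$. It is normalized and equals $K$ near $S$, and $\Phi(K_m)\in L^1$ by Step 3.

A global section of $\cF_m\otimes L^k$ has the form $(\Id-v_IN)s_I$ on $X_I$, where $s_I$ is a section of $\cF\otimes L^k$ with poles of finite order along the divisors $(f_a)_{i_a}=0$. Every $x\notin T_m$ lies in some $X_I$ with $|(f_a)_{i_a}(x)|\geq\frac12|f_a(x)|$ for all $a$. For that $I$, the quantities $|s_I|_K$, $|v_I|$ and $\phi^{\pm1}$ are bounded at $x$ by a negative power of the distance from $T_m$. The same argument applies to the dual sheaf. So $K_m$ is moderate.

These models converge on $S$. We take $\Psi_m=\Id$ if $q=2$, and $\Psi_m=\Id-v_{(1,\dots,1)}N$ if $q=1$. The latter extends across $T$ by reflexivity, so it is an isomorphism off the divisor $\prod_a(f_a)_1=0$. The bound on $\err(K_m)$ follows from Step 3 and $\sqrt2\,\|p_1-p\|_{L^1}<\eps$.
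\end{proof}

It remains to choose $N_0$ so that $\xi$ points against the error on most of $X$.

\begin{lem}\label{direction}
Let $(\cF,T,K)$ be a regular model and $\eps>0$. There are $N_0$ and $p$ as in Proposition \ref{step} with
$$\int_{X\setminus S}|\Phi(K)+p\,\xi|\leq\sqrt{1-1/r}\;\err(K)+\eps .$$
\end{lem}

\begin{proof}
Write $\Phi=\Phi(K)$. Choose a compact set $X_0\subset X\setminus(S\cup T)$ on which $\Phi\neq0$, and which carries all but $\eps/2$ of $\err(K)$. Take $k_0$ such that $\cF\otimes L^{k_0}$ and $(\wedge^2\cF)^*\otimes L^{k_0}$ are globally generated.

Sections $s$ and $\Omega$ of twists of these two sheaves give the square-zero endomorphism $N_0(v)=\Omega(s,v)\,s$. Call $(s,\Omega)$ \emph{good at $x$} if $N_0(x)\neq0$ and
$$-\tr(\Phi\xi)>\sqrt{2/r}\,|\Phi|\quad\text{at }x .$$
This is an open condition, and it depends only on the lines spanned by $s(x)$ and $\Omega(x)$.

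At $y\in X_0$, let $v_-,v_+$ be unit eigenvectors of $\Phi$ for the smallest and largest eigenvalues $\lambda_-,\lambda_+$. Choose $s(y)=v_-$ and $\Omega(y)=v_-^*\wedge v_+^*$. Then $-\tr(\Phi\xi)=\lambda_+-\lambda_-$ at $y$. Since $\Phi$ is trace-free, $|\Phi|^2\leq r(\lambda_+-\lambda_-)^2/4$. So this pair is good at $y$.

By compactness and the Lebesgue number lemma, there are distinct points $y_i\in X_0$ and pairs $(s_i,\Omega_i)$, finite in number, such that $(s_i,\Omega_i)$ is good at every $x\in X_0$ to which $y_i$ is nearest. Here nearest means that $|\ell_{y_i}(x)|$ is maximal. Put
$$s=\sum_i\ell_{y_i}^ks_i,\qquad\Omega=\sum_i\ell_{y_i}^k\Omega_i .$$
Almost every $x$ has a unique nearest point $y_i$, and the $i$-th terms dominate at $x$ as $k\to\infty$. So, for large $k$, the pair $(s,\Omega)$ is good on a subset of $X_0$ which carries all but $\eps$ of $\err(K)$.

Let $p=-\frac12\tr(\Phi\xi)$ on this subset and $p=0$ elsewhere. As $|\xi|^2=2$, on the subset we have $|\Phi+p\xi|^2=|\Phi|^2-2p^2\leq(1-1/r)|\Phi|^2$.
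\end{proof}

\begin{thm}\label{zero}
Every regular model is the limit on $S$ of regular models $(\cF_j,\Sing\cF_j,K_j)$ with $\err(K_j)\to0$.
\end{thm}

\begin{proof}
Apply Lemma \ref{direction}, Proposition \ref{step} and Proposition \ref{reg} in turn. They show that a regular model with error $\err$ is a limit on $S$ of regular models $(\cF',\Sing\cF',K')$ with error at most $\sqrt{1-1/r}\,\err+\eps$, for any given $\eps>0$. Repeat this finitely many times and pass to a diagonal sequence.
\end{proof}

\section{Proof of the theorems}

We first pass from a small error in $L^1$ to stability and to an exact solution.

\begin{prop}\label{exact}
Let $H$ be a normalized Hermitian-Einstein metric on $E$ near $S$. Suppose that the interior of $S$ contains a closed ball $B_0$ on which no non-zero trace-free endomorphism is parallel. Let $(\cF_j,T_j,K_j)$, with $T_j=\Sing\cF_j$, be regular models which converge on $S$ to $(E,H)$ and satisfy $\err(K_j)\to0$. Then, for large $j$, the sheaf $\cF_j$ is stable and has a normalized moderate Hermitian-Einstein metric $H_j$. Moreover $\Psi_j^*H_j\to H$ in $C^\infty_{loc}$ on the interior of $S$.
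\end{prop}

\begin{proof}
Since $\Phi(H)=0$, we have $\sup_S|\Phi(K_j)|\to0$. Hence $\eps_j=\int_X|\Phi(K_j)|\to0$. In Steps 1, 2 and 4 the constants do not depend on $j$.

\smallskip
$\bullet$ \emph{Step 1. A Poincar\'e inequality and stability.} Let $v$ be a bounded trace-free endomorphism of $\cF_j$, locally Lipschitz off a thin set, with $\nabla v\in L^2$. We claim that, for large $j$,
\begin{equation}\label{poin}
\int_X|v|^2\leq C\int_X|\nabla v|^2 .
\end{equation}
Thin sets have zero capacity, so $|v|\in W^{1,2}(X)$ and $v\in W^{1,2}(B_0)$. By Rellich's theorem and the hypothesis on $B_0$, the inequality $\|v\|_{L^2(B_0)}\leq C\|\nabla v\|_{L^2(B_0)}$ holds for the connection of $H$. It persists under small perturbations of the connection, so it holds for $K_j$. Kato's inequality and the scalar Poincar\'e inequality show that $|v|$ is within $C\|\nabla v\|_{L^2}$ of a constant in $L^2(X)$. The two estimates together give \eqref{poin}.

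Let $\cF'\subset\cF_j$ be saturated of rank $0<r'<r$, with orthogonal projection $\pi$. By \eqref{sub} and Lemma \ref{remov}(2), $\dbar\pi\in L^2$ and
$$\deg\cF'-\frac{r'}r\deg\cF_j=\int_X\tr(\pi\Phi(K_j))-\int_X|\dbar\pi|^2 .$$
Apply \eqref{poin} to $v=\pi-\frac{r'}r\Id$, for which $|v|^2\geq\frac12$ and $|\nabla v|^2=2|\dbar\pi|^2$. The right side above is then at most $\sqrt r\,\eps_j-C^{-1}$. So $\cF_j$ is stable for large $j$.

\smallskip
$\bullet$ \emph{Step 2. An integral estimate.} Fix a large $j$ and drop it from the notation. If $T=\emptyset$, let $H^t$ be the normalized solution on $X^t=X$ given by Proposition \ref{known}(1). Otherwise let $t$ be a small regular value of $\tau$, and let $H^t$ solve \eqref{HE} on $X^t=\{\tau\geq t\}$ with boundary values $K$. Put $h=K^{-1}H^t$ on $X^t$ and $h=\Id$ elsewhere. The maximum principle gives $\det h=1$. Set
$$u=\log\frac{\tr h}r\geq0,\qquad P=\frac h{\tr h}.$$
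Then $P$ is Lipschitz. The function $u$ vanishes to second order on $\partial X^t$, so $u\in C^{1,1}(X)$. Since $0<P\leq\Id$ and $|P|\leq1$, \eqref{key} gives
\begin{equation}\label{subsol}
\Delta u\geq|\partial_KP|^2-|\Phi(K)|\quad\text{almost everywhere on }X .
\end{equation}
As $\int_X\Delta u=0$, we obtain $\int_X|\partial_KP|^2\leq\eps_j$ and $\|\Delta u\|_{L^1}\leq2\eps_j$. By \eqref{poin} and \eqref{L1},
$$\|P-r^{-1}\Id\|_{L^2}^2\leq C\eps_j,\qquad\|u-\bar u\|_{L^1}\leq C\eps_j .$$
The first estimate shows that $|P-r^{-1}\Id|\leq\eps_j^{1/4}$ on a set of at least half the volume of $X$. On that set $u=-r^{-1}\log\det(rP)\leq C\eps_j^{1/4}$. The second estimate now gives
\begin{equation}\label{small}
\|u\|_{L^1}\leq C\eps_j^{1/4},
\end{equation}
uniformly in $t$.

\smallskip
$\bullet$ \emph{Step 3. The limit $t\to0$.} Suppose that $T\neq\emptyset$. By \eqref{subsol}, \eqref{small} and the mean value inequality, $u$ is locally bounded on $X\setminus T$, uniformly in $t$. By Proposition \ref{known}(3), a subsequence of $H^t$ converges in $C^\infty_{loc}(X\setminus T)$ to a normalized solution $H_j$. It also satisfies \eqref{small}.

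We check that $H_j$ is moderate. Write $K=e^{-w}\widetilde K$ with $\widetilde K$ induced. Then $w=O(1+|\log\tau|)$, and $\Delta w\geq-C$ because $\tr\Theta(K)$ is constant. Let $s_i$ be generating sections of $\cF\otimes L^k$, and put
$$y=w+\log\sum_i|s_i|^2_{H^t}.$$
On $X^t$ we have $\Delta y\geq-C$ and $y\leq u+C_1$, with constants independent of $t$. The function $(y-C_1-1)^+$ vanishes near $\partial X^t$. Extended by zero, it is a weak subsolution of $\Delta\geq-C$ on $X$, and it is at most $u$. By \eqref{small} and the mean value inequality, it is bounded uniformly in $t$. Hence $\sum_i|s_i|^2_{H_j}\leq Ce^{-w}$, and so $H_j\leq C\tau^{-M}K$ for some $M$. The determinants of the two metrics agree, so a reverse inequality of the same form holds.

\smallskip
$\bullet$ \emph{Step 4. Convergence.} Put $h_j=K_j^{-1}H_j$ and $u_j=\log(\tr h_j/r)\geq0$. On the interior of $S$ we have $\Delta u_j\geq-\sup_S|\Phi(K_j)|$, and the right side tends to zero. By \eqref{small} and the mean value inequality, $u_j\to0$ locally uniformly there. Since $\det h_j=1$, this means that $h_j\to\Id$. Proposition \ref{known}(3) turns this into $C^\infty_{loc}$ convergence.
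\end{proof}

\medskip
{\bf Proof of Theorems \ref{thm1} and \ref{thm2}}

Take $q=1$ for Theorem \ref{thm1} and $q=2$ for Theorem \ref{thm2}. Choose $x_1\notin S\cup\Sing E$. Shrink the domain of $H$ so that $x_1$ is not in its closure. Define $H$ near $x_1$ as the normalization of the solution in Lemma \ref{germ}(2), in a local holomorphic frame of $E$. By Lemma \ref{convex}, there is a $q$-rationally convex set $S'$, inside the new domain of $H$, whose interior contains $S\cup\{x_1\}$. We apply the preceding results with $S'$ in place of $S$, and with $B_0$ a small ball around $x_1$.

Choose an embedding $E\to B$ off $\Sing E$, and a smooth metric on $B$ which induces $H$ near $S'$. This defines a regular model. By Theorem \ref{zero}, it is the limit on $S'$ of regular models whose errors tend to zero. In the case of Theorem \ref{thm1}, Proposition \ref{deform} allows us to take the sheaves of the form \eqref{syz}. Proposition \ref{exact} now gives both theorems.
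\hfill$\Box$

\medskip
{\bf Proof of Corollaries \ref{cor1} and \ref{cor2}}

If $D=\{s=0\}$, the sets $\{|s|\geq1/i\}$ are rationally convex by Lemma \ref{convex}, and they exhaust $X\setminus D$. Corollary \ref{cor1} follows from Theorem \ref{thm1} by a diagonal argument.

By Grauert's theorem, holomorphic vector bundles on $\mathbb C^n$ are trivial. So a connection as in Corollary \ref{cor2} comes from a Euclidean solution $H^0$ on the trivial bundle, with $\det H^0=1$. Use the coordinates of Lemma \ref{germ}. The sets $\{|\ell_x|\geq c\}$ are rationally convex, and they are comparable to coordinate balls as $c\to1$. Thus there is a constant $C_0$ such that, for any $R$ and all small $t$, one of them lies between the balls of radii $tR$ and $C_0tR$.

By Lemma \ref{germ}(1), there is a solution for $\omega$ on the ball of radius $2C_0tR$ whose dilation by $t^{-1}$ is as close to $H^0$ as we wish. Approximate it by Theorem \ref{thm1} with $E=\cO_X^{\oplus r}$. Then let $R\to\infty$ along a diagonal sequence.
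\hfill$\Box$

\begin{rem}\label{sharp}
(1) If $n=2$, every compact $S$ is $2$-rationally convex. Given $x\notin S$, take a smooth hyperplane section $Y=\{a=0\}$ through $x$. Sums of sufficiently many points of the open set $Y\setminus S$ cover the Jacobian of $Y$. So, for large $k$, some section of $L^k|_Y$ vanishes at $x$ and has no zero on $S$. Extend it to $X$ and pair it with $a^k$.

(2) In any dimension, an algebraic curve $S$ is $2$-rationally convex, since two general hyperplanes through $x\notin S$ have no common point on $S$.

(3) The convexity hypothesis cannot be dropped when $n\geq3$. Let $X=\mathbb P^n$ with the Fubini-Study metric, let $S$ be a plane, and let $E=\cO(1)\oplus\cO(-1)$. Proposition \ref{known}(2), applied to the complement of a small ball, gives a normalized solution near $S$. A reflexive sheaf which is isomorphic to $E$ near $S$ as a smooth bundle has $c_1=0$ and $c_2=-1$. By Bogomolov's inequality, it is not stable.

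(4) The theorems have no analogue for holomorphic Higgs fields. On $\mathbb P^n$ there are no non-zero symmetric differentials, so the Higgs field of every reflexive Higgs sheaf is nilpotent. A local solution with a non-nilpotent Higgs field is therefore not a limit of global ones.
\end{rem}

\end{document}
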